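\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Sp{\mathbb{S}^{N-1}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill $\Box$\medskip}

\begin{document}
\title{\bf Crystallographic pinning of bistable fronts\\ in spatially periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the speed of bistable pulsating fronts in $\R^N$ as a function of their direction, in the regime where it may vanish. We prove that the depinning threshold jumps at every rational direction where it is positive, and that just below the threshold the speed has an isolated conical zero in that direction. No nondegeneracy condition is needed. The threshold is continuous at nonresonant directions, so that in a generic planar medium its discontinuities are exactly the rational directions. The same results hold on $\Z^N$. This settles the problem of crystallographic pinning in all rational directions, which was known for nonlinearities close to a sawtooth and, generically, along the lattice axes.
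\end{abstract}

\section{Introduction}
\noindent
We consider the reaction-diffusion equations
\begin{equation}\label{eq}
u_t=\Delta u+f(x,u,a),\qquad (t,x)\in\R\times\R^N,
\end{equation}
where $N\ge2$ and the parameter $a\in[0,\bar a]$ measures the advantage of the state $1$ over the state $0$. The function $f$ is of class $C^\infty$ on $\T^N\times\R\times[0,\bar a]$, with $\T^N=\R^N/\Z^N$. It is bistable in the following sense.
\begin{itemize}
\item[(A1)] At $u=0$ and $u=1$ one has $f=0$ and $f_u<0$. Moreover $\partial_af>0$ for $0<u<1$, and $\int_{\T^N\times[0,1]}f(x,u,0)\,dx\,du=0$.
\item[(A2)] Every $\Z^N$-periodic steady state $0<p<1$ is linearly unstable: the largest eigenvalue of $\Delta+f_u(x,p,a)$ on $\T^N$ is positive.
\end{itemize}
After changing $f$ outside a neighborhood of $0\le u\le 1$, we can fix $L,\gamma>0$ and $\sigma\in(0,1/2)$ such that
\begin{equation}\label{stab}
|f_u|\le L\ \text{ everywhere},\qquad f_u\le-\gamma\ \text{ for $u\le\sigma$ and for $u\ge1-\sigma$}.
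\end{equation}

\begin{definition}[Pulsating fronts]
A pulsating front with direction $e\in\Sp$ and speed $c\in\R$ is an entire solution $0<u<1$ of \eqref{eq} of the form $u(t,x)=U(x\cdot e-ct,x)$, where $U(\xi,\cdot)$ is $\Z^N$-periodic and $U(\xi,\cdot)$ tends uniformly to $1$ as $\xi\to-\infty$ and to $0$ as $\xi\to+\infty$.
\end{definition}

We use the following known facts. Under (A1) and (A2), a pulsating front exists for every $e$ and $a$, and its speed $c(e,a)$ is unique \cite{D,GR,DG}. If $c(e,a)\ne0$, then $U$ is decreasing in $\xi$ and $c(e,a)$ has the sign of $\int_{\T^N\times[0,1]}f$, see \cite{BH,D,G}. Hence $c(e,0)=0$ and $c(e,a)\ge0$. Our last assumption is that all fronts move at the end of the parameter range:
\begin{itemize}
\item[(A3)] $c(e,\bar a)>0$ for every $e\in\Sp$.
\end{itemize}
An example is $f=\lambda u(1-u)(u-\theta_x+a)$ with $\bar a=1/4$, where $\theta_x$ is smooth and periodic with mean $1/2$, $|\theta_x-1/2|\le1/8$, and $\lambda>0$ is small. Indeed, intermediate periodic steady states are then close to $1/2-a$, where the mean of $f_u$ is positive, and (A3) follows by comparison with a homogeneous equation.

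The direction $e$ is \emph{pinned} when $c(e,a)=0$. Its \emph{depinning threshold} is
$$a^*(e)=\sup\{a\in[0,\bar a];\ c(e,a)=0\}.$$
We set $\Lambda_e=\{k\in\Z^N;\ k\cdot e=0\}$. We call $e$ \emph{rational} if $\Lambda_e$ has rank $N-1$, and \emph{nonresonant} if $\Lambda_e=\{0\}$. In the plane, every direction is of one of these two kinds.

Let us recall what is known about the dependence on $e$. Assuming that no direction is pinned, Guo \cite{G} established the continuity and differentiability of the speeds in $e$, and deduced that the extreme values of these speeds bound the speed of every transition front in the sense of \cite{BH}. He pointed out that this regularity should be lost when stationary fronts exist. Such fronts do occur \cite{X,DHZ}, and Ding and Giletti \cite{DG} built media in which some directions are pinned and others are not. We refer to \cite{GHR} for the role of these speeds in the Cauchy problem.

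The structure of the set of pinned directions has been studied mostly for the lattice equation
\begin{equation}\label{lat}
u_t(t,x)=\sum_{|x'-x|=1}\big(u(t,x')-u(t,x)\big)+f(u(t,x),a),\qquad x\in\Z^N,
\end{equation}
for which pinning goes back to Keener \cite{K}. For $N=2$ and a sawtooth nonlinearity, Cahn, Mallet-Paret and Van Vleck \cite{CMV} computed the threshold and found it discontinuous exactly at the rational directions. A front may thus be blocked although all fronts with nearby directions move. This is called \emph{crystallographic pinning}. Mallet-Paret \cite{MP2} extended it to nonlinearities close to the sawtooth. Hoffman and Mallet-Paret \cite{HM} asked whether it is universal, and proved it for the two lattice axes under a generic nondegeneracy condition. To our knowledge the other rational directions have remained open, and there is no general result for \eqref{eq}. Continuity of the threshold at irrational directions has analogues for Frenkel--Kontorova chains \cite{WMWQ} and for a one-phase free boundary problem \cite{F}.

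Our first result says that the threshold can only jump when a resonance is broken.

\begin{theorem}\label{th1}
Assume (A1)--(A3). Then $c(e,a)=0$ if and only if $a\le a^*(e)$, and $a^*$ is upper semicontinuous with values in $[0,\bar a)$. If $e_n\to e$ and $e_n\perp\Lambda_e$, then $a^*(e_n)\to a^*(e)$. In particular, $a^*$ is continuous at every nonresonant direction.
\end{theorem}

The main result is that crystallographic pinning occurs in every rational direction where there is any pinning at all.

\begin{theorem}\label{th2}
Assume (A1)--(A3), and let $e$ be a rational direction with $a^*(e)>0$. There are $\delta\in(0,a^*(e))$ and $\beta,C_0>0$ such that
\begin{equation}\label{cone}
\beta|e'-e|\le c(e',a)\le C_0|e'-e|\quad\text{for }|e'-e|\le\delta\text{ and }a^*(e)-\delta\le a\le a^*(e).
\end{equation}
In particular,
$$a^*(e')<a^*(e)-\delta\quad\text{for }0<|e'-e|\le\delta.$$
Furthermore, for $a$ as in \eqref{cone} and any unit vector $d\perp e$, there are $\nu\in[\beta,C_0]$ and an entire solution $0<u<1$ with $u_t>0$ such that
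\begin{equation}\label{step}
u\Big(t+\frac{k\cdot d}{\nu},x+k\Big)=u(t,x)\quad\text{for all }k\in\Lambda_e,
\end{equation}
and $u(t,x)\to1$ (resp. $0$) as $x\cdot e\to-\infty$ (resp. $+\infty$), uniformly in $(t,x)$.
\end{theorem}

So the differentiability in $e$ fails on a whole interval of parameters. The solution \eqref{step} is a transition front with the fixed interface $e^\perp$, hence with zero global mean speed, and yet it is not stationary. It describes a step running along a pinned facet, as in the theory of crystal growth \cite{BCF}.

The condition $a^*(e)>0$ cannot be dropped, as homogeneous media show, but it holds generically. Let $\mathcal Z$ be the Fr\'echet space of smooth functions $\zeta(x,u)$ on $\T^N\times\R$ which are supported in $\{-1\le u\le2\}$, vanish at $u=0$ and $u=1$, and have zero integral over $\T^N\times[0,1]$.

\begin{theorem}\label{th3}
Assume (A1)--(A3). These assumptions hold for $f+\zeta$ when $\zeta$ is in some open neighborhood $\mathcal O$ of $0$ in $\mathcal Z$. For all $\zeta$ in a residual subset of $\mathcal O$, the threshold of $f+\zeta$ is positive at every rational direction.
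\end{theorem}

\begin{corollary}
If $N=2$, then $a^*$ is discontinuous at $e$ if and only if $e$ is rational and $a^*(e)>0$. For a generic medium, the discontinuities of $a^*$ are exactly the rational directions.
\end{corollary}

For \eqref{lat}, the function $f$ does not depend on $x$, and (A2) means that $f(\cdot,a)$ has a single zero in $(0,1)$, at which $f_u>0$.

\begin{theorem}\label{th4}
Theorems \ref{th1}, \ref{th2} and \ref{th3} hold for \eqref{lat}, with $\zeta$ independent of $x$. Moreover, let $N=2$ and $f=\lambda u(1-u)(u-\frac12+a)$, $0\le a<\frac12$. For all $\lambda>0$ outside a countable set, $a^*$ is discontinuous at every rational direction and continuous at every irrational one.
\end{theorem}

Two points are left open. When $N\ge3$, we do not decide whether $a^*$ jumps at directions which are resonant but not rational. We also do not know whether the countable set in Theorem \ref{th4} is empty.

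As in \cite{MP2,HM}, the starting point is that pinned fronts with directions tending to $e$ produce a stationary step on a pinned front of direction $e$. The ordering by lattice translations which we use comes from Aubry--Mather theory \cite{B}. The new point is that no stationary step exists at the threshold, however degenerate the critical front is. Formally, the height $S(y)$ of a step satisfies $DS''+b(S)S'+r(S)=O(S'^2)$ with $D>0$. Criticality gives $r\ge0$. The symmetry of the linearized operator gives $|b|\le C|r'|$, hence $b^2\le Cr$. The drift can then be absorbed, and $S$ cannot decrease to a limit. We turn this into a sliding argument.

Section 2 contains general properties of the fronts, the proof of Theorem \ref{th1} and the linearization in a rational direction. Theorems \ref{th2} and \ref{th3} are proved in Section 3, and Theorem \ref{th4} in Section 4.

\section{Properties}
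\noindent
We omit $a$ from the notation when it is fixed. A function $v$ on $\R^N$ is \emph{front-like} in the direction $e$ if it tends uniformly to $1$ as $x\cdot e\to-\infty$ and to $0$ as $x\cdot e\to+\infty$. It is \emph{$e$-monotone} if $v(\cdot+k)\le v$ for all $k\in\Z^N$ with $k\cdot e\ge0$, in which case it is $\Lambda_e$-periodic. A \emph{stationary front} is a front-like stationary solution with values in $(0,1)$.

\subsection{General properties}

\begin{lemma}\label{comp}
Set $C_0=1+L$.
\begin{itemize}
\item[(i)] Let $\underline u$ and $\overline u$ be a bounded subsolution and a bounded supersolution for $t\le0$. If at each point one has $\underline u\le\overline u$, or $\underline u\le\sigma$, or $\overline u\ge1-\sigma$, then $\underline u\le\overline u$ everywhere.
\item[(ii)] Let $w$ be a bounded entire supersolution such that, for some $M$, $w\ge1-\sigma$ when $x\cdot e-ct\le-M$ and $w\le\sigma$ when $x\cdot e-ct\ge M$. Then $c(e,a)\le c$. The opposite inequality holds for subsolutions. In particular, $c(e,a)$ is nondecreasing in $a$ and $c(e,a)\le C_0$.
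\item[(iii)] If $c(e,a)=0$, there is an $e$-monotone stationary front, and $c(e',a)\le C_0|e'-e|$ for all $e'\in\Sp$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Where $\underline u>\overline u$, both values lie in one of the two ranges of \eqref{stab}. So $z=(\underline u-\overline u)_+$ is a bounded ancient subsolution of $z_t=\Delta z-\gamma z$, and $z=0$.

(ii) Suppose that the pulsating front $u$ is faster than $c$. After a large lattice translation of $u$, (i) applies and gives $u\le w$ for $t\le0$. Then $u\le w$ for all $t$, which is false for large $t$. Subsolutions are treated in the same way. The last statements follow by taking for $w$ the front of a larger parameter, or $\min(1,\exp(C_0t-x\cdot e))$.

(iii) Let $u$ be a stationary front. By (i), $u(\cdot+k)\le u$ when $k\cdot e$ is large. Hence $\inf_{k\cdot e\le0}u(\cdot+k)$ is an $e$-monotone supersolution lying between two translates of $u$. The solution starting from it decreases to an $e$-monotone stationary front $U$.

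Write $e'=e\cos\alpha+d\sin\alpha$ with $d\perp e$, $|d|=1$. By (ii) we may assume $0<\alpha<\pi/2$. Since $C_0=1+L$, the function
$$w(t,x)=\min\Big(1,\inf_{k\in\Z^N}\big[U(x-k)+\exp(C_0t-x\cdot d-k\cdot e\cot\alpha)\big]\Big)$$
is an infimum of supersolutions. If $x\cdot e'-C_0t\sin\alpha$ is very negative, then for each $k$ either $U(x-k)\ge1-\sigma$ or the exponential exceeds $1$. If it is very large, both terms are at most $\sigma/2$ for some $k$. Thus $c(e',a)\le C_0\sin\alpha$ by (ii).
\end{proof}

From now on, the \emph{front} of $(e,a)$ is a pulsating front if $c=c(e,a)>0$, and an $e$-monotone stationary front if $c=0$. In both cases $u_t\ge0$ and
\begin{equation}\label{mon}
u(t+T,x+k)\le u(t,x)\quad\text{for }k\in\Z^N,\ k\cdot e\ge cT.
\end{equation}
Parabolic estimates bound all fronts uniformly in $C^3$, and we extract locally convergent subsequences without further comment.

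\begin{lemma}\label{cpt}
Let $u_n$ be fronts with directions $e_n\to e$ and speeds $c_n\ge0$, for reactions which vanish at $0$ and $1$ and converge smoothly to $f(\cdot,\cdot,a)$. Any limit $v$ of functions $u_n(t_n,\cdot+k_n)$, $k_n\in\Z^N$, is either $0$, or $1$, or front-like in the direction $e$.
\end{lemma}

\begin{proof}
The set $\mathcal L$ of these limits is closed and invariant under $\Z^N$. Each $v\in\mathcal L$ is the value at $t=0$ of an entire solution $u$ with $u_t\ge0$ and $u(t+T,\cdot+k)\le u(t,\cdot)$ for $k\cdot e>C_0T\ge0$. Hence, as $k\cdot e\to\pm\infty$, the functions $u(t,\cdot+k)$ converge to periodic steady states $p_\pm\in\mathcal L$, with $p_+\le v\le p_-$. It is therefore enough to show that $\mathcal L$ contains no periodic steady state $0<p<1$.

Suppose that $u_n(t_n,\cdot+k_n)\to p$, and fix a ball $B$ and a small $\eps>0$. We claim that there is $z>0$ with $\Delta z+bz\le0$ and $|b-f_u(x,p)|\le C\eps$ in $B$. If $c_n=0$ along a subsequence, take $z=u_n(\cdot+k_n)-u_n(\cdot+k_n+k)$ with $k\cdot e>0$ and $n$ large. If $c_n>0$, translations are time shifts and we may take $k_n=0$. Choose $s_n<t_n$ such that $\max_{\overline B}(u_n(t_n,\cdot)-u_n(s_n,\cdot))=\eps$. The limit of $u_n(s_n,\cdot)$ is a subsolution $v\le p$ with $\max_{\overline B}(p-v)=\eps$, and we take $z=p-v$. In both cases $z>0$ by the strong maximum principle.

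The claim gives $\int|\nabla\phi|^2-b\phi^2\ge0$ for $\phi\in C_c^\infty(B)$. Since $\eps$ and $B$ are arbitrary, $\int|\nabla\phi|^2-f_u(x,p)\phi^2\ge0$ for all $\phi\in C_c^\infty(\R^N)$. Testing with wide cut-offs of the periodic principal eigenfunction contradicts (A2).
\end{proof}

\subsection{Continuity}

\begin{proof}[Proof of Theorem \ref{th1}]
{\it Step 1: upper semicontinuity.} Let $(e_n,a_n)\to(e,a)$ with $c(e_n,a_n)=0$. Translate the stationary fronts so that they take the value $1/2$ in the unit cube. By Lemma \ref{cpt}, their limit is a stationary front, so $c(e,a)=0$. Thus the set $\{c=0\}$ is closed. Together with (A3) and the monotonicity in $a$, this proves the first assertions.

{\it Step 2: an ordered continuum of subsolutions.} Let $e_n\to e$ with $e_n\perp\Lambda_e$. Suppose that, along a subsequence, $c(e_n,a)>0$ for some $a<a^*(e)$, and let $u_n$ be the corresponding fronts. In the locally uniform topology, the sets $\{u_n(t,\cdot);\ t\in\R\}\cup\{0,1\}$ are compact, connected, totally ordered and invariant under $\Z^N$. A subsequence converges in the Hausdorff sense to a set $\mathcal V$ with the same properties. The elements of $\mathcal V$ are $e$-monotone subsolutions, and those different from $0$ and $1$ are front-like by Lemma \ref{cpt}. The map $v\mapsto\int v\exp(-|x|)\,dx$ is an increasing homeomorphism from $\mathcal V$ onto an interval. Hence the order intervals of $\mathcal V$ are connected.

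Let $\overline U$ be a stationary front of $(e,a^*(e))$. It is a strict supersolution for the parameter $a$. Let $U'$ be any limit of translates $\overline U(\cdot+k_j)$ with $k_j\cdot e$ bounded. Then, for every $M>0$,
\begin{equation}\label{gap}
v\in\mathcal V,\ v\le U'\quad\Longrightarrow\quad\inf_{|x\cdot e|\le M}(U'-v)>0.
\end{equation}
Otherwise, after further translations, a subsolution would touch a strict supersolution from below.

{\it Step 3: sliding.} Let $v^*$ be the largest element of $\mathcal V$ below $\overline U$. It is not $1$, and it is not $0$ by Lemma \ref{comp}(i). Choose $v_j\in\mathcal V$ with $v_j\ge v^*$, $v_j\not\equiv v^*$ and $v_j\to v^*$. Since $\mathcal V$ is totally ordered, for each $k$ with $k\cdot e>0$ we have $v_j\le v^*(\cdot-k)$ for large $j$. As $v_j\not\le\overline U$, Lemma \ref{comp}(i) gives points $x_j$ with
$$v_j(x_j)>\overline U(x_j),\qquad v_j(x_j)>\sigma,\qquad\overline U(x_j)<1-\sigma.$$
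So $x_j\cdot e$ is bounded. Take $k_j\in\Z^N$ with $x_j-k_j\to\bar x$, and let $v''$, $v'$, $U'$ be the limits of the translates by $k_j$ of $v^*$, $v_j$, $\overline U$. Then
$$v''\le U',\qquad v'(\bar x)\ge U'(\bar x),\qquad v''\le v'\le v''(\cdot-k)\ \text{ whenever }k\cdot e>0.$$
By the last property, the intervals $(v''(x+k),v'(x+k))$, $k\in\Z^N/\Lambda_e$, are disjoint. Hence $\int_{\R^N/\Lambda_e}(v'-v'')\le1$, and $v'-v''$ tends to $0$ at infinity in $\R^N/\Lambda_e$. On $\mathcal I=\{v\in\mathcal V;\ v''\le v\le v'\}$, locally uniform convergence is therefore uniform.

The set $\{v\in\mathcal I;\ v\le U'\}$ is closed and contains $v''$. It is open in $\mathcal I$ by \eqref{gap} and Lemma \ref{comp}(i), if we take $M$ so large that $v'\le\sigma$ or $U'\ge1-\sigma$ at each point with $|x\cdot e|\ge M$. Since $\mathcal I$ is connected, $v'\le U'$. This contradicts \eqref{gap} at $\bar x$. Hence $\liminf a^*(e_n)\ge a^*(e)$.
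\end{proof}

\subsection{Linearization in a rational direction}
\noindent
Let $e$ be rational, $\Lambda=\Lambda_e$ and $\mathcal C=\R^N/\Lambda$. The slabs $\{|x\cdot e|\le M\}$ are compact in $\mathcal C$, and integrals are now taken over $\mathcal C$. Put $\rho(x)=1/\cosh(\eta\,x\cdot e)$. We fix $\eta\in(0,1/3)$ so small that $\rho$, $\rho^2$ and all functions $\cosh(\eta(x\cdot d-\tau))$ with $|d|=1$ satisfy $\Delta g\le\gamma g/2$. Let $X^m$ be the Banach space of functions $z$ on $\mathcal C$ such that $z/\rho$ is bounded in $C^{m,1/2}$.

A \emph{barrier} for $(e,a)$ is a front-like function $W$ on $\mathcal C$ such that $\min(|W|,|1-W|)\le C\rho$ and
$$\Delta W+f(x,W,a)\le-\kappa\rho\quad\text{for some }\kappa>0.$$
It remains a barrier under every $C^1$-small perturbation of the reaction which vanishes at $u=0$ and $u=1$. By Lemma \ref{comp}(ii), \emph{there is no barrier for $(e,a^*(e))$}.

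Let $U$ be a $\Lambda$-periodic stationary front. By \eqref{stab} and the maximum principle, $\min(U,1-U)\le C\rho^2$. Set $H=\Delta+f_u(x,U)$, and let $\mu(U)$ be the top of its spectrum in $L^2(\mathcal C)$. Outside a compact set, $H$ coincides with an operator $\Delta+b_0(x)$ with $b_0\le-\gamma$. The latter is invertible from $X^2$ to $X^0$, by comparison with $\rho$ and Schauder estimates. So $H:X^2\to X^0$ is Fredholm of index $0$, and its essential spectrum in $L^2$ lies in $(-\infty,-\gamma]$. If $\mu(U)\ge0$, it is a simple eigenvalue, with an eigenfunction $0<\psi\in X^2$ normalized by $\int\psi^2=1$.

\begin{lemma}\label{LS}
If $\mu(U)\ne0$, there is a barrier. If $\mu(U)=0$, there is a smooth curve $s\mapsto(W_s-U,r(s))\in X^2\times\R$, defined for small $|s|$, such that
\begin{equation}\label{W}
\Delta W_s+f(x,W_s)=r(s)\rho,\qquad W_0=U,\qquad\partial_sW_0=\psi,\qquad r(0)=r'(0)=0.
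\end{equation}
\end{lemma}

\begin{proof}
If $\mu(U)<0$, solve $Hz=\rho$. If $\mu(U)>0$, take $z=\psi-\eps\rho$ with $\eps$ small. In both cases $z\in X^2$ and $Hz\ge\kappa\rho$ for some $\kappa>0$. Then $U-\eps'z$ is a barrier for small $\eps'>0$.

If $\mu(U)=0$, the operator
\begin{equation}\label{border}
X^2\times\R\ni(z,r)\longmapsto\Big(Hz-r\rho,\int z\psi\Big)\in X^0\times\R
\end{equation}
has index $0$. It is injective, as one sees by multiplying the first component by $\psi$. Hence it is invertible. We apply the implicit function theorem to the system $\Delta W+f(x,W)=r\rho$, $\int(W-U)\psi=s$.
\end{proof}

\section{Propagating speeds near a rational direction}
\noindent
We keep the notation of Section 2.3.

\subsection{Two key lemmas}
\noindent
Here $a=a^*(e)$ and $d$ is a unit vector orthogonal to $e$. Since there is no barrier, Lemma \ref{LS} shows that every $\Lambda$-periodic stationary front $U$ has $\mu(U)=0$, and that $r\ge0$ in \eqref{W}. The first lemma bends $U$ into a strict subsolution.

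\begin{lemma}\label{sub}
Let $U$ be a $\Lambda$-periodic stationary front. There is $C>0$ with the following property. For every large $K$ there is $\kappa>0$ such that, for all small $\eps>0$, with
$$\ell=\frac1{2\eps},\qquad S(y)=-\frac1K\ln(1+\eps y),\qquad y=x\cdot d-\tau,$$
there are functions $w_\tau$, $\tau\in\R$, defined in the strips $\{|y|\le\ell\}$ and satisfying
\begin{equation}\label{w}
\Delta w_\tau+f(x,w_\tau)\ge\kappa\eps^2\rho,\qquad|w_\tau-U-S(y)\psi|\le C\big(S(y)^2+\eps\big).
\end{equation}
They are bounded in $C^{2,1/2}$ and uniformly Lipschitz continuous in $\tau$.
\end{lemma}

\begin{proof}
{\it Step 1: the drift.} Dots denote derivatives in $s$. Let $H_s=\Delta+f_u(x,W_s)$, so that $H_s\dot W_s=r'(s)\rho$. For small $s$, the operator \eqref{border} remains invertible with $H_s$ in place of $H$. We thus find $(\chi_s,b(s))\in X^2\times\R$, smooth in $s$, such that
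\begin{equation}\label{chi}
H_s\chi_s+2\partial_d\dot W_s=b(s)\rho.
\end{equation}
Multiply by $\dot W_s$ and integrate. Since $H_s$ is symmetric and $\int\dot W_s\partial_d\dot W_s=0$, we get
$$b(s)\int\rho\dot W_s=r'(s)\int\rho\chi_s.$$
Hence $|b|\le C|r'|$ for small $s$, and $b(0)=0$.

Next we use Glaeser's inequality for the nonnegative function $r$. Let $C_1>0$ bound $|r''|$ near $0$. For small $s$ the number $r'(s)$ is small, and Taylor's formula gives
$$0\le r\Big(s-\frac{r'(s)}{C_1}\Big)\le r(s)-\frac{r'(s)^2}{2C_1}.$$
Therefore $b^2\le Cr$, which implies
\begin{equation}\label{absorb}
r(s)+b(s)q\ge-Cq^2\quad\text{for all $q\in\R$ and all small $s$}.
\end{equation}

{\it Step 2: the diffusivity.} Let $(\omega,D)\in X^2\times\R$ solve
\begin{equation}\label{om}
H\omega+\psi+2\partial_d\chi_0=D\rho.
\end{equation}
We claim that $D>0$. The functional
$$Q(\chi)=\int\psi^2+4\psi\,\partial_d\chi+|\nabla\chi|^2-f_u(x,U)\chi^2$$
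is continuous on $H^1(\mathcal C)$. Since $H\chi_0=-2\partial_d\psi$, we have
$$Q(\chi_0)=\int\psi(\psi+2\partial_d\chi_0)=D\int\rho\psi.$$
If $\chi=\psi h$ has compact support, an integration by parts gives $Q(\chi)=\int\psi^2|d+\nabla h|^2$. On the slab $\{|x\cdot e|\le1\}$, the function $\partial_dh$ has mean zero and $\psi$ has a positive minimum. So $Q$ is bounded below by a positive constant on a dense subset of $H^1(\mathcal C)$, and $D>0$.

{\it Step 3: the subsolution.} With $S=S(y)$, define
$$w_\tau(x)=W_S(x)+S'\chi_S(x)+S''\omega(x).$$
In the strip, $|S|\le1/K$ and the $j$-th derivative of $S$ is $O(\eps^j)$, uniformly in $K\ge1$. This gives the second inequality in \eqref{w} and the regularity statements. Differentiating, and expanding $f$ at $W_S$, we obtain
\begin{align*}
\Delta w_\tau+f(x,w_\tau)={}&\Delta W_S+f(x,W_S)+S'\big(H_S\chi_S+2\partial_d\dot W_S\big)\\
&+S''\big(H_S\omega+\dot W_S+2\partial_d\chi_S\big)+O\big((S'^2+\eps^3)\rho\big),
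\end{align*}
where the derivatives on the right are taken at fixed $s=S$. By \eqref{om}, the factor of $S''$ is $(D+O(|S|))\rho$. Moreover $S''=KS'^2$. Using \eqref{W}, \eqref{chi} and \eqref{absorb}, we find
$$\Delta w_\tau+f(x,w_\tau)\ge\big[(KD-C)S'^2-C\eps^3\big]\rho,$$
with $C$ independent of $K$ and $\eps$. Since $|S'|\ge2\eps/(3K)$, the result follows by taking $K$ large and then $\eps$ small.
\end{proof}

The second lemma rules out stationary steps.

\begin{lemma}\label{nostep}
Let $V$ be a stationary front of $(e,a^*(e))$ such that $V(\cdot+k)\le V$ for all $k\in\Lambda$ with $k\cdot d>0$. Then $V$ is $\Lambda$-periodic.
\end{lemma}

\begin{proof}
{\it Step 1: choice of the parameters.} As $k\cdot d\to+\infty$ with $k\in\Lambda$, the translates $V(\cdot+k)$ converge to their infimum $U$, which is a $\Lambda$-periodic stationary front. Suppose that $V\not\equiv U$. Then $V>U$. Fix $M\ge1$ such that $U,V\le\sigma/2$ for $x\cdot e\ge M$ and $U,V\ge1-\sigma/2$ for $x\cdot e\le-M$. In the slab $\Sigma=\{x\in\R^N;\ |x\cdot e|\le M\}$ we have
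\begin{equation}\label{ends}
V-U\to0\ \text{ uniformly as }x\cdot d\to+\infty,\qquad V-U\ge m>0\ \text{ for }x\cdot d\le0.
\end{equation}
For the second property, write $x=x_0+k$ with $x_0$ in a fixed compact set, $k\in\Lambda$ and $k\cdot d<0$.

Apply Lemma \ref{sub} with $K$ large and then $\eps$ small. Since $\psi\ge\psi_0>0$ in $\Sigma$, we can ensure that $|w_\tau-U|\le\min(m,\sigma)/2$ everywhere and that, in $\Sigma$,
\begin{equation}\label{sign}
w_\tau-U\ge\frac{\psi_0}{22K}\ \text{ for }y\le-\frac\ell5,\qquad w_\tau<U\ \text{ for }y\ge\frac\ell5.
\end{equation}
For $-\ell\le\tau\le\ell/2$, set
$$g=\frac{4\cosh(\eta y)}{\cosh(\eta\ell)},\qquad h(\tau)=\max\Big(-\frac12,\ \sup_{|y|\le\ell}(w_\tau-g-V)\Big).$$
For $\ell-2\le|y|\le\ell$ we have $g\ge2$, hence $w_\tau-g-V\le-1/2$. In particular $h$ is continuous. For $|y|\le\ell/2$ we have $g\le8\exp(-\eta\ell/2)$.

{\it Step 2: sliding.} Take $\tau=\ell/2$ and a point of $\Sigma$ with $-\ell/3\le y\le-\ell/5$. There $x\cdot d\ge\ell/6$, so $V-U$ and $g$ tend to $0$ as $\eps\to0$. By \eqref{sign}, $h(\ell/2)>0$ for small $\eps$.

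Now suppose that $h(\tau)\ge0$, and let $x_n$ be a maximizing sequence. It stays in $\{|y|\le\ell-2\}$. The uniform $C^{2,1/2}$ bounds give
\begin{equation}\label{max}
\limsup_{n\to\infty}\Delta(w_\tau-g-V)(x_n)\le0.
\end{equation}
Also $w_\tau-V=h(\tau)+g+o(1)$ at $x_n$, and $g$ has a positive lower bound. If $x_n\notin\Sigma$, then \eqref{stab} and \eqref{w} give at $x_n$
$$\Delta(w_\tau-g-V)\ge\gamma(w_\tau-V)-\frac\gamma2g\ge\frac\gamma2g-o(1).$$
By \eqref{max}, this is impossible for large $n$. Thus $x_n\in\Sigma$ and $w_\tau(x_n)>V(x_n)$ for large $n$.

By \eqref{ends} and \eqref{sign}, this forces $x_n\cdot d>0$ and $y<\ell/5$. It follows that $\tau\ne-\ell$, which proves $h(-\ell)<0$. It also follows that $|y|\le\ell/2$ at $x_n$. If moreover $h(\tau)=0$, then at $x_n$
$$\Delta(w_\tau-g-V)\ge\frac{\kappa\eps^2}{\cosh(\eta M)}-8(L+\gamma)\exp\Big(-\frac{\eta}{4\eps}\Big)-o(1).$$
For small $\eps$, this contradicts \eqref{max}. So the continuous function $h$ changes sign on $[-\ell,\ell/2]$ without vanishing, which is absurd.
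\end{proof}

\subsection{Proof of Theorem \ref{th2}}
\noindent
The upper bound in \eqref{cone} is Lemma \ref{comp}(iii).

{\it Step 1: limits of tilted fronts.} Let $a_n\to a>0$ and
$$e_n=e\cos\alpha_n+d_n\sin\alpha_n,\qquad0<\alpha_n\to0,\qquad d_n\to d,$$
where the $d_n$ are unit vectors orthogonal to $e$. Let $u_n$ be the front of $(e_n,a_n)$ and $c_n$ its speed. We show that suitable translates of $u_n$ converge to an entire solution $u$ such that \emph{$u(0,\cdot)$ is front-like, but is not a $\Lambda$-periodic stationary solution}.

Let $\underline U$ be an $e$-monotone stationary front of $(e,0)$. It is a strict subsolution for the parameter $a$. Choose $M$ such that $\underline U\le\sigma$ for $x\cdot e\ge M$ and $\underline U\ge1-\sigma$ for $x\cdot e\le-M$. Let $P$ be a compact set with $P+\Lambda=\{-M-1\le x\cdot e\le M\}$. Fix $k_0\in\Lambda$ with $k_0\cdot d>0$, so that $k_0\cdot e_n>0$ for large $n$. On $P$, the functions $u_n(0,\cdot+jk_0)$ decrease from $1$ to $0$ as $j$ runs through $\Z$. After a translation, we may assume that $j=0$ is the last index for which they lie above $\underline U$ on $P$. In the limit,
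$$u(0,\cdot)\ge\underline U\ \text{ on }P,\qquad u(0,x_0+k_0)\le\underline U(x_0)\ \text{ for some }x_0\in P.$$
By Lemma \ref{cpt}, $v=u(0,\cdot)$ is front-like.

Suppose that $v$ is stationary and $\Lambda$-periodic. Then $v\ge\underline U$ on $P+\Lambda$, with equality at $x_0$. Since $v(\cdot+k)\le v$ for $k\cdot e>0$, we also have $v\ge1-\sigma$ for $x\cdot e\le-M$. Lemma \ref{comp}(i) gives $v\ge\underline U$ everywhere. So a strict subsolution touches a solution from below, which is impossible.

{\it Step 2: the lower bound.} If the lower bound in \eqref{cone} fails for all $\delta$ and $\beta$, there are sequences as in Step 1 with $a=a^*(e)$ and $c_n/\sin\alpha_n\to0$. Fix $T\ge0$ and $k\in\Z^N$ such that either $k\cdot e>0$, or $k\in\Lambda$ and $k\cdot d>0$. Then $k\cdot e_n\ge c_nT$ for large $n$. By \eqref{mon},
$$u(t+T,\cdot+k)\le u(t,\cdot)\quad\text{for all }t\in\R,\ T\ge0.$$
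As $u_t\ge0$, the limit $V=\lim_{t\to+\infty}u(t,\cdot)$ is a stationary solution, and
$$V(\cdot+k)\le u(0,\cdot)\le V\quad\text{for all such }k.$$
Hence $V$ is a stationary front to which Lemma \ref{nostep} applies, and $V$ is $\Lambda$-periodic. Taking $k=k_0$, we get $u(0,\cdot)=V$. This contradicts Step 1. Thus \eqref{cone} holds, and the inequality for $a^*(e')$ follows.

{\it Step 3: the moving step.} Let $a$ be as in \eqref{cone}, and apply Step 1 with $a_n=a$ and $d_n=d$. Along a subsequence, $c_n/\sin\alpha_n\to\nu\in[\beta,C_0]$. The identities $u_n(t+k\cdot e_n/c_n,x+k)=u_n(t,x)$ give \eqref{step}. Since $c_n\to0$, \eqref{mon} shows that, for $k\cdot e>0$,
$$u(0,\cdot+k)\le u(t,\cdot)\le u(0,\cdot-k)\quad\text{for all }t\in\R.$$
So the limits as $x\cdot e\to\pm\infty$ are uniform in time. If $u$ were stationary, it would be $\Lambda$-periodic by \eqref{step}, contrary to Step 1. The strong maximum principle then gives $u_t>0$. \hfill$\Box$

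\subsection{Proof of Theorem \ref{th3}}
\noindent
Assumption (A1) persists under small perturbations $\zeta\in\mathcal Z$. So does (A2), by compactness, because every periodic steady state $0<p<1$ takes a value in $[\sigma,1-\sigma]$. So does (A3), by Lemma \ref{cpt} and Step 1 of the proof of Theorem \ref{th1}. This gives $\mathcal O$. By Baire's theorem, it remains to prove that, for each rational $e$, the condition $a^*(e)>0$ is open and dense in $\mathcal O$.

Suppose that $a^*(e)>0$, and let $U$ be an $e$-monotone stationary front of $(e,a^*(e))$. For small $\eps>0$, the function $U+\eps\rho$ is a barrier for $(e,0)$. This follows from $\partial_af>0$ on a compact slab, and from \eqref{stab} outside it. Barriers persist under small perturbations, so the condition is open.

Suppose that $a^*(e)=0$, and let $U$ be an $e$-monotone stationary front of $(e,0)$. By Lemma \ref{LS}, $\mu(U)=0$. The translates $U(\cdot+k)$, $k\in\Z^N/\Lambda\simeq\Z$, are strictly ordered and accumulate only at $0$ and $1$. Hence there are a small ball $B$ centered at $0$ and $\delta>0$ such that the set $\{x\in B,\ |u-U(x)|<\delta\}$ lies in $\{0<u<1\}$ and meets the graph of no other translate. Let $0\le\phi\in C_c^\infty(B)$ be nonzero, and let $\chi\in C_c^\infty(-\delta,\delta)$ be odd with $\chi'(0)=1$. Extend
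$$\zeta(x,u)=-\phi(x)\,\chi(u-U(x))$$
periodically in $x$. Then $\zeta\in\mathcal Z$, and $U$ is still a stationary front for $f+\eps\zeta$. For every $\eps>0$ the potential of $H$ has been lowered on an open set, so now $\mu(U)<0$. By Lemma \ref{LS} there is a barrier, and the new threshold is positive. (Perturbations of this kind are classical for creating gaps in Aubry--Mather theory; compare \cite{FM}.) \hfill$\Box$

\section{The lattice equation}

\begin{proof}[Proof of Theorem \ref{th4}]
{\it Step 1: the general statements.} By \cite{MP1}, equation \eqref{lat} has in each direction a front $U(x\cdot e-ct)$ with a nonincreasing profile and a unique speed. If $c\ne0$, multiplying the profile equation by $U'$ gives $c\int U'^2=\int_0^1f$. So the facts recalled in the introduction hold.

We repeat Sections 2 and 3 with $x\in\Z^N$, with $\Delta$ the discrete Laplacian, and with sums instead of integrals. The weak and strong maximum principles remain valid. The spaces $X^m$ all become the space of functions on $\Z^N/\Lambda$ bounded by a multiple of $\rho$. There are four changes.

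First, $C_0$ is replaced by $L+4N$ in Lemma \ref{comp}.

Second, in Step 1 of the proof of Theorem \ref{th1}, we normalize a stationary front by $u(0)\ge1/2>u(x')$ for a neighbor $x'$ of $0$. Its limit is again neither $0$ nor $1$.

Third, let $(\mathbf e_i)$ be the canonical basis, and set
$$Bz(x)=\sum_id_i\big(z(x+\mathbf e_i)-z(x-\mathbf e_i)\big),\qquad Az(x)=\frac12\sum_id_i^2\big(z(x+\mathbf e_i)+z(x-\mathbf e_i)\big).$$
In the proof of Lemma \ref{sub}, the operator $2\partial_d$ is replaced by $B$, and \eqref{om} by $H\omega+A\psi+B\chi_0=D\rho$. Taylor's formula in $y$ gives the same expansion of $\Delta w_\tau+f(w_\tau)$, the factor of $S''$ being $H_S\omega+A\dot W_S+B\chi_S$. Since $B$ is skew-symmetric, $|b|\le C|r'|$ as before. The functional $Q$ becomes
$$Q(\chi)=\langle\psi,A\psi\rangle+2\langle\psi,B\chi\rangle-\langle\chi,H\chi\rangle,$$
and again $Q(\chi_0)=D\langle\rho,\psi\rangle$. For finitely supported $\chi=\psi h$,
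$$Q(\chi)=\sum_{x,i}\psi(x)\psi(x+\mathbf e_i)\big(d_i+h(x+\mathbf e_i)-h(x)\big)^2.$$
Along a fixed lattice path from $0$ to some $k\in\Lambda$ with $k\cdot d>0$, the oriented increments in the last bracket add up to $k\cdot d$. So $Q$ has a positive lower bound, and $D>0$.

Fourth, in Section 3.3 we take $\zeta(u)=-\chi(u-U(0))$.

{\it Step 2: the cubic satisfies (A3).} Let $N=2$ and $f=\lambda u(1-u)(u-\frac12+a)$. Suppose that there are stationary fronts for parameters $a_n\to1/2$, normalized as above. Their limit solves $-\Delta u=\lambda u^2(1-u)\ge0$ on $\Z^2$. It is constant by recurrence, hence equal to $1/2$, which is not a solution. So (A3) holds for some $\bar a<1/2$ depending on $\lambda$.

{\it Step 3: pinning for all but countably many $\lambda$.} Fix a rational $e$, and let $Z$ be the set of $\lambda>0$ for which $a^*(e)=0$. It is enough to prove that $Z$ has no accumulation point in $(0,\infty)$.

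For small $a$, the constant $\sigma$ in \eqref{stab} can be chosen independent of $\lambda$. If $\lambda$ is large, the function equal to $1$ for $x\cdot e\le0$ and to $\sigma$ for $x\cdot e>0$ is then a supersolution. By Lemma \ref{comp}(ii), $Z$ is bounded.

Let $\lambda_*>0$ be a limit of points $\lambda_n\in Z\setminus\{\lambda_*\}$. We claim that $Z$ contains a neighborhood of $\lambda_*$. If not, there are $\lambda_m'\to\lambda_*$ and $0<a_m\to0$ with $e$-monotone stationary fronts $U_m$. By Lemma \ref{cpt}, after translations they converge to a stationary front $U$ for $(\lambda_*,0)$. Since $\min(U_m,1-U_m)\le C\rho^2$ uniformly in $m$, we have $U_m-U\to0$ in $X^2$.

There is no barrier for $(\lambda_*,0)$, because it would persist for $(\lambda_n,0)$. So $\mu(U)=0$. The analytic implicit function theorem shows that, near $(U,0,\lambda_*,0)$, the solutions $(W,r,\lambda,a)$ of $\Delta W+f(W)=r\rho$ are given by analytic functions $W(s,\lambda,a)$ and $r(s,\lambda,a)$. Moreover,
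$$\partial_ar(0,\lambda_*,0)=\frac{\langle\psi,\lambda_*U(1-U)\rangle}{\langle\psi,\rho\rangle}>0.$$
If $r(s,\lambda_n,0)<0$, then $W$ is a barrier. If $r(s,\lambda_n,0)>0$, then $1-W(-x)$ is a barrier, by the symmetry of the balanced cubic. Both are excluded since $\lambda_n\in Z$. Thus $r(\cdot,\lambda_n,0)\equiv0$ for large $n$, and by analyticity $r(s,\lambda,0)\equiv0$. It follows that $r>0$ for small $a>0$, which contradicts the existence of $U_m$. This proves the claim.

The set of accumulation points of $Z$ is therefore open, closed and bounded in $(0,\infty)$, hence empty. So $Z$ is countable, and so is the union of these sets over all rational $e$. For $\lambda$ outside this union, Theorems \ref{th1} and \ref{th2} for \eqref{lat} give the conclusion.
\end{proof}

\end{document}
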